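\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Cb}{\overline{\mathbb C}_+}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\defeq}{\stackrel{\rm{def}}{=}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\rad}{{\rm rad}}
\newcommand{\sol}{{\rm sol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Newton's law for arbitrary data]
{Newton's law for arbitrary finite mass data in slowly varying potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing Gross-Pitaevskii equation on the line with potential $V(x)=W(hx)$, and data which are only assumed to be bounded in $L^2$. The local Zakharov-Shabat spectra of a solution define a measure on the space of positions, velocities and amplitudes. We prove that on the time scale $1/h$ this measure is transported by the flow of $v^2/2+W$, through all collisions and caustics. As a consequence, generic data of any size resolve into solitons and radiation, all of which obey Newton's law. For every datum the amplitudes of all solitons are conserved up to times $o(h^{-2})$.
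\end{abstract}

\maketitle

\section{Introduction}

We study the focusing cubic Schr\"odinger equation in an external field which changes on the long scale $1/h$:
\begin{equation}\label{eq:gp}
i\partial_tu+\tfrac12\partial_x^2u-V(x)u+|u|^2u=0\,,\qquad V(x)=W(hx)\,,\quad 0<h\le1\,.
\end{equation}
Throughout, $W\in C^2(\RR;\RR)$ is bounded together with its first two derivatives. Holmer and Zworski \cite{HZ} proved, for $W\in C^3$, that a solution which starts as a soliton,
\[
\eta_{y,v,\gamma,\mu}(x)\defeq e^{i\gamma+iv(x-y)}\mu\sech(\mu(x-y))\,,
\]
stays within $h^{2-\delta}$ of a soliton up to time $\delta\log(1/h)/(Ch)$. To leading order its center obeys Newton's law. A general datum contains several solitons, perhaps infinitely many, and radiation of comparable mass. In a potential well these never part for good: the solitons collide repeatedly and the radiation refocuses on them. We show that Newton's law nevertheless governs every solution of finite mass.

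Scattering theory attaches to $u\in L^2(\RR)$ a bounded holomorphic function $a(\zeta;u)$ of $\zeta=v+i\mu\in\CC_+$. Its zeros $\zeta_j=v_j+i\mu_j$ are the velocities and amplitudes of the solitons contained in $u$. The trace formula, recalled in \S\ref{s:sp}, spreads the mass $\|u\|^2=\int|u|^2$ over the closed half plane:
\begin{equation}\label{eq:mu}
\mm[u]=\sum_j2\mu_j\delta_{\zeta_j}+\nu\,,\qquad |\mm[u]|=\|u\|^2\,.
\end{equation}
Here $|\cdot|$ is the total mass, and $\nu\ge0$ lives on the real axis and is the velocity distribution of the radiation. We call $\mm[u]$ the \emph{mass spectrum} of $u$.

Let $u_h$ be bounded in $L^2$, with $h\to0$, possibly along a sequence. We say that $u_h$ has the \emph{nonlinear semiclassical measure} $m$, a finite positive measure on $\RR\times\Cb$, if
\begin{equation}\label{eq:def}
\mm[\,u_h\one_{I/h}\,]\longrightarrow m(I\times\bullet)\quad\text{vaguely,}
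\end{equation}
for every bounded interval $I$ with $m(\partial I\times\Cb)=0$. Thus we cut out a macroscopic piece of the wave and record the solitons and radiation it contains. Every bounded sequence has a subsequence with such a measure (Proposition \ref{p:meas}). Let $\Phi_T$ be the flow on $\RR\times\Cb$ of
\begin{equation}\label{eq:newton}
\frac{dX}{dT}=v\,,\qquad\frac{dv}{dT}=-W'(X)\,,\qquad\frac{d\mu}{dT}=0\,.
\end{equation}

\begin{thm}\label{t:1}
Let $u_h$ solve \eqref{eq:gp}, with $u_h(0)$ bounded in $L^2$ and having the nonlinear semiclassical measure $m_0$. Then for every $T\in\RR$ the family $u_h(T/h)$ has the nonlinear semiclassical measure
\[
m_T=(\Phi_T)_*m_0\,.
\]
\end{thm}

No smallness, regularity, decay or spectral condition is imposed. Infinitely many solitons, multiple eigenvalues, bound states, spectral singularities and caustics are all allowed. On this time scale no soliton is created or destroyed.

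The measure also describes the solution itself. It has the form
\[
m_T=\sum_j2\mu_j\delta_{(X_j(T),\,v_j(T)+i\mu_j)}+m_T^\rad\,,
\]
where $m_T^\rad$ is a measure on the plane $\mu=0$.

\begin{thm}\label{t:2}
In Theorem \ref{t:1} assume also that $\|u_h(0)\|^2\to|m_0|$.

\noindent{\rm(a)} For every $T$ and every bounded continuous $\varphi$,
\[
\int\varphi(hx)|u_h(T/h,x)|^2dx\longrightarrow\int\varphi(X)\,dm_T\,.
\]
{\rm(b)} Suppose that the points $X_j(T)$ are distinct and that $m_T^\rad$ charges no line $X={\rm const}$. Then there are $\gamma_{j,h}$ and $x_{j,h}$, with $hx_{j,h}\to X_j(T)$, such that
\[
u_h(T/h)=\sum_{j\le N(h)}\eta_{x_{j,h},\,v_j(T),\,\gamma_{j,h},\,\mu_j}+r_h\,,\qquad
\sup_y\|r_h\|_{L^2(y,y+1)}\to0\,.
\]
Here $N(h)$ is the number of solitons if that is finite, and $N(h)\to\infty$ otherwise. Moreover $\|r_h\|^2\to|m_T^\rad|$, and $m_T^\rad$ is the ordinary Wigner measure of $r_h$:
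\[
\langle p(hx,D_x)r_h,r_h\rangle\longrightarrow\int p\,dm_T^\rad\,,\qquad p\in C_c^\infty(\RR^2)\,.
\]
{\rm(c)} If $u_h(0)=u_0\in L^2$ does not depend on $h$, then $m_0=\delta_0\otimes\mm[u_0]$, so {\rm(a)} applies. If the zeros of $a(\bullet;u_0)$ are simple with distinct real parts, and $\nu$ has no atoms, then {\rm(b)} applies for almost every $T$.
\end{thm}

The conditions in (c) are weaker than the customary genericity assumptions of scattering theory. Indeed, if $u_0\in L^1\cap L^2$ and $a$ has no real zeros, then $\nu=\pi^{-1}\log(1/|a(v)|)\,dv$.

For the solitons we have quantitative statements on a much longer time scale. Let $\mu_1(t)\ge\mu_2(t)\ge\cdots$ be the imaginary parts of the zeros of $a(\bullet;u(t))$, with multiplicity. If the list is finite we complete it by zeros.

\begin{thm}\label{t:3}
Let $u$ be any solution of \eqref{eq:gp} with $\|u(0)\|^2\le M$.

\noindent{\rm(a)} For every $\epsilon>0$ and all $t$,
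\[
\sup_k|\mu_k(t)-\mu_k(0)|\le\epsilon+C_{M,\epsilon}\|W''\|_\infty h^2|t|\,.
\]
{\rm(b)} Suppose that $|\mu_j(0)-\mu_k(0)|\ge\theta>0$ for all $k\ne j$. Then for $|t|\le c/h^2$ the zero $v_j+i\mu_j$ remains simple, and there is a locally Lipschitz function $x_j(t)$ with $\|u(t)\|_{L^2(x_j-C,x_j+C)}\ge c$ and
\begin{equation}\label{eq:mod}
\dot x_j=v_j+\OO(h)\,,\qquad\dot v_j=-V'(x_j)+\OO(h^2)\,,\qquad\dot\mu_j=\OO(h^2)\,.
\end{equation}
The constants in {\rm(b)} depend only on $M$, $\theta$, $\|W'\|_\infty$ and $\|W''\|_\infty$.
\end{thm}

By \eqref{eq:mod} and Gronwall's inequality, $(hx_j,v_j)$ is within $Che^{Ch|t|}$ of a solution of \eqref{eq:newton}. The energy $v_j^2/2+V(x_j)$ is conserved up to $o(1)$ for $t=o(h^{-2})$, if $v_j(0)$ is bounded. In a well this allows $o(1/h)$ passages through a background of arbitrary size.

Newton's law for one soliton was first proved by Bronski and Jerrard \cite{BJ}. It was developed in \cite{FGJS},\cite{Ke},\cite{JFGS},\cite{HZ}, and recently in \cite{AC}. Bambusi and Maspero \cite{BM} reach very long times for weak potentials. For several solitons we mention the fast collisions of \cite{AFS}, the double solitons of the modified KdV equation in \cite{HPZ}, and Potter's numerical study \cite{Po} of \eqref{eq:gp}. All these works start close to a finite dimensional family of solutions. Large data have been treated by inverse scattering when $V=0$; see \cite{BJM} for soliton resolution in weighted spaces. That method needs conserved scattering data, and here the eigenvalues move by $\OO(1)$ in time $1/h$. We know of no earlier description of the large data dynamics of \eqref{eq:gp} on this time scale.

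The function $\psi(T,X)=h^{-1/2}u(T/h,X/h)$ solves
\[
ih\partial_T\psi+\tfrac12h^2\partial_X^2\psi-W\psi+h|\psi|^2\psi=0\,.
\]
So Theorem \ref{t:1} gives the semiclassical limit of this equation for all $L^2$ bounded data. It is the nonlinear counterpart of the propagation of Wigner measures \cite{Ge},\cite{LP}. The Wigner measure itself is not propagated, as a single soliton shows; see \cite{CFMS} for such failures at focal points. The idea of attaching a local spectrum to each macroscopic point comes from the physics of soliton gases and generalized hydrodynamics \cite{EK},\cite{DY},\cite{KCB}. Our theorem corresponds to the zero density limit of the kinetic equations proposed there. Perturbation formulas for eigenvalues go back to Kaup and Newell \cite{KN}, and local conservation laws built from the spectral problem were used to great effect in \cite{HKV}.

The proof does not compare $u$ with an approximate solution. From the Jost solution we form a density $\rho(x,\zeta)\ge0$, a nonlinear Husimi function of $u$. It satisfies
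\[
\partial_t\rho+v\partial_x\rho-V'\partial_v\rho=-\partial_xe+\OO(h^2)
\]
away from the eigenvalues. The term $\partial_xe$ is as large as the others, and $e$ cannot be computed from the spectrum. However, in the limit the amount by which $m_T$ fails to solve Liouville's equation is a \emph{harmonic} function of $\zeta$. The Cauchy-Schwarz inequality bounds this function by $C(\mu\log(1/|a|))^{1/2}$. That is too small for a pole at an eigenvalue, and it vanishes on the real axis. Hence the function is zero.

We describe the spectral problem in \S\ref{s:sp}, derive the equation for $\rho$ in \S\ref{s:ev}, and relate $\rho$ to the measures \eqref{eq:def} in \S\ref{s:me}. The harmonic function argument is in \S\ref{s:main}, and \S\ref{s:ode} turns its conclusion into transport along \eqref{eq:newton}. The three theorems are proved in \S\S\ref{s:12} and \ref{s:3}.

We use without proof the following facts about the Cauchy problem \cite{Caz}. Equation \eqref{eq:gp} is globally well posed in $C(\RR;L^2)\cap L^4_{\rm loc}(\RR;L^\infty)$, the mass is conserved, and $H^2$ data give solutions in $C(\RR;H^2)\cap C^1(\RR;L^2)$. Otherwise we need only classical function theory and the definition of Wigner measures.

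\section{The spectral problem and the mass spectrum}\label{s:sp}

The material of this section is classical \cite{ZS},\cite{FT}; see \cite{KT} for $L^2$ potentials. We give short proofs in our normalization. From now on $M$ is fixed and $\|u\|^2\le M$.

\subsection{Jost solutions}
For $\zeta=v+i\mu\in\CC_+$ put
\[
U=\begin{pmatrix}0&\bar u\\-u&i\zeta\end{pmatrix}.
\]
Let the column $\Psi=(A,B)^t$ and the row $\tilde\Psi=(\tilde A,\tilde B)$ be the bounded solutions of
\begin{equation}\label{eq:zs}
\partial_x\Psi=U\Psi\,,\ \ \Psi(-\infty)=(1,0)^t\,,\qquad
\partial_x\tilde\Psi=-\tilde\Psi U\,,\ \ \tilde\Psi(+\infty)=(1,0)\,.
\end{equation}
The first problem is equivalent to
\begin{equation}\label{eq:volt}
A(x)=1+\int_{-\infty}^x\bar uB\,dy\,,\qquad B(x)=-\int_{-\infty}^xe^{i\zeta(x-y)}uA\,dy\,.
\end{equation}
Let $u^*_\mu\defeq e^{-\mu|\bullet|}*|u|$. This function tends to $0$ at infinity, and $\|u^*_\mu\|\le2\|u\|/\mu$. When we iterate \eqref{eq:volt}, the $k$th term of $A$ is bounded by $(\int|u|u^*_\mu)^k/k!$. This gives existence and uniqueness.

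The series also converges when $\bar u$ is replaced by an unrelated $L^2$ function and $\zeta$ by $\zeta+b(x)$, $\|b\|_\infty<\mu/2$, and it is holomorphic in these data. By Cauchy's estimates $\Psi\in L^\infty$ is a smooth function of $(\zeta,u,b)$, with derivatives at $b=0$ bounded in terms of $M$ and $1/\mu$. The same holds for $\tilde\Psi$.

Write $\delta_b\Psi$ for the derivative in the direction $b\in L^\infty$, so that $\delta_1=\partial_\zeta$. It vanishes at $-\infty$ and solves $\partial_x\delta_b\Psi=U\delta_b\Psi+(0,ibB)^t$. Therefore
\begin{equation}\label{eq:var}
\tilde\Psi\,\delta_b\Psi=i\int_{-\infty}^xbB\tilde B\,dy\,,\qquad
\det(\Psi,\delta_b\Psi)=i\int_{-\infty}^xe^{i\zeta(x-y)}bAB\,dy\,.
\end{equation}

The product $\tilde\Psi\Psi$ does not depend on $x$, and we define
\[
a(\zeta;u)\defeq A\tilde A+B\tilde B=A(+\infty)=\tilde A(-\infty)\,.
\]
Let $n=|\Psi|^2>0$ and $\tilde n=|\tilde\Psi|^2>0$. Then $\partial_xn=-2\mu|B|^2$ and $\partial_x\tilde n=2\mu|\tilde B|^2$. So $n$ decreases from $1$ to $|a|^2$, and $\tilde n$ increases from $|a|^2$ to $1$. With \eqref{eq:volt} this gives
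\begin{equation}\label{eq:bds}
|B|,|\tilde B|\le u^*_\mu\,,\qquad\|B\|^2,\|\tilde B\|^2\le\frac1{2\mu}\,,\qquad|A-1|\le\frac M\mu\,.
\end{equation}
In particular $|a|,|A|\ge1/2$ when $\mu>2M$. Since $A(x)=a(\zeta;u\one_{(-\infty,x)})$ and $\tilde A(x)=a(\zeta;u\one_{(x,\infty)})$, we also have
\begin{equation}\label{eq:cut}
|a(\zeta;u)-a(\zeta;u\one_{(-\infty,x)})\,a(\zeta;u\one_{(x,\infty)})|\le|B(x)|\,.
\end{equation}

The column $e^{i\zeta x}(\tilde B,-\tilde A)^t$ solves the same equation as $\Psi$. Hence at a zero $\zeta_j$ of $a$ there are real numbers $x_j,\gamma_j$ with
\begin{equation}\label{eq:norm}
\Psi=e^{i\gamma_j+i\zeta_j(x-x_j)}(\tilde B,-\tilde A)^t\,,\qquad n=e^{-2\mu_j(x-x_j)}\tilde n\,.
\end{equation}
For $u=\eta_{y,v,\gamma,\mu}$ and $\zeta=v+i\mu$ one checks that $A=(1+e^{2\mu(x-y)})^{-1}$ and $B=-u/2\mu$. So $\zeta$ is a zero, and $x_j=y$.

Our basic quantity is the \emph{spectral density}
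\begin{equation}\label{eq:rho}
\rho(x,\zeta;u)\defeq\frac{\mu|B|^2}{n}=-\frac12\partial_x\log n\ge0\,,\qquad\int\rho\,dx=\log\frac1{|a|}\,.
\end{equation}

\subsection{The mass spectrum}
For $\zeta\in\CC_+$ and $\zeta'=v'+i\mu'\in\Cb$ let
\[
K(\zeta,\zeta')=\frac1{2\mu'}\log\left|\frac{\zeta-\bar\zeta'}{\zeta-\zeta'}\right|
=\frac1{4\mu'}\log\Big(1+\frac{4\mu\mu'}{|\zeta-\zeta'|^2}\Big)\,,
\]
extended to $\mu'=0$ by continuity: $K(\zeta,v')=\mu/|\zeta-v'|^2$. This kernel is harmonic in $\zeta\ne\zeta'$, depends on $v,v'$ only through $v-v'$, and satisfies
\begin{equation}\label{eq:K}
0<K\le\frac{\mu}{|\zeta-\zeta'|^2}\,,\qquad\int K\,dv\le\pi\,.
\end{equation}
We write $K\mm(\zeta)=\int K(\zeta,\zeta')\,d\mm(\zeta')$.

A positive measure on $\Cb$, or on $\RR\times\Cb$, is called \emph{admissible} if its mass is at most $M$ and its restriction to $\mu>0$ is a sum of point masses, each of weight $2\mu$. Repetitions are allowed, and their number is the \emph{multiplicity} of an atom. Admissible measures are supported in $\mu\le M/2$.

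\begin{lem}\label{l:comp}
The admissible measures form a vaguely compact set. On $\Cb$, an admissible $\mm$ is determined by the values of $K\mm$ for $\mu>2M$, and $\mm_k\to\mm$ implies $K\mm_k(\zeta)\to K\mm(\zeta)\in[0,\infty]$ for every $\zeta\in\CC_+$.
\end{lem}
\begin{proof}
At most $M/2\epsilon$ of the point masses have $\mu\ge\epsilon$. So a vague limit is admissible, and its atoms in $\mu>0$ are the limits, with multiplicity, of the approximating atoms. If $\zeta$ is an atom of $\mm$, it follows that $K\mm_k(\zeta)\to\infty$. If not, a neighborhood of $\zeta$ carries no $\mm_k$ mass for large $k$. Outside of it $K(\zeta,\bullet)$ is continuous and vanishes at infinity, so again $K\mm_k(\zeta)\to K\mm(\zeta)$.

The function $K\mm$ is harmonic off a discrete set, so it is determined by its values on an open set. Its logarithmic poles determine the atoms in $\CC_+$. What remains is the Poisson integral of the boundary part.
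\end{proof}

\begin{lem}\label{l:trace}
There is a unique admissible measure $\mm[u]$ with $\log(1/|a|)=K\mm[u]$. Its mass is $\|u\|^2$.
\end{lem}
\begin{proof}
We have $|a|\le1$ and $a(i\mu)\to1$ as $\mu\to\infty$. The canonical factorization of bounded holomorphic functions \cite[Chapter II]{Ga} gives $\log(1/|a|)=K\mm$, with $\mm$ of the form \eqref{eq:mu}. By \eqref{eq:bds} the zeros lie in $\mu'\le M$.

Take $\zeta=i\mu$ and let $\mu\to\infty$. Then $A\to1$ and $n\to1$ uniformly, and $\mu B\to-u$ in $L^2$ by \eqref{eq:volt}. So $\mu K\mm(i\mu)=\int|\mu B|^2/n\to\|u\|^2$. Also $\mu K(i\mu,\zeta')\to1$ boundedly on $\mu'\le M$. Fatou's lemma shows that $\mm$ is finite, and dominated convergence shows that $|\mm|=\|u\|^2$.
\end{proof}

By the two lemmas, vague convergence of mass spectra is equivalent to convergence of $|a|$ for $\mu>2M$. In particular $\mm[u]$ is continuous in $u$, and adding $o_{L^2}(1)$ to a family does not change \eqref{eq:def}.

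\section{Evolution of the spectral density}\label{s:ev}

Multiplying $u$ by a phase has the same effect as adding a function of $x$ to $\zeta$. When that function is nearly constant, the result is nearly a shift in velocity. The next proposition makes this precise.

\begin{prop}\label{p:law}
Let $u$ solve \eqref{eq:gp}. Then
\begin{equation}\label{eq:at}
\partial_ta=i\int V'B\tilde B\,dx\,,\qquad\partial_\zeta a=i\int B\tilde B\,dx\,.
\end{equation}
In the sense of distributions in $(t,x)$,
\begin{equation}\label{eq:law}
\partial_t\rho+\partial_x(v\rho+e)-V'\partial_v\rho=R\,,\qquad e=-\frac{\mu\Im(uA\bar B)}{n}\,,
\end{equation}
where
\begin{equation}\label{eq:lawb}
\|e\|_{L^1}^2\le M\mu\log\frac1{|a|}\,,\qquad
\|R\|_{L^1}\le\frac{\|V''\|_\infty}{\mu^2|a|^4}\,,\qquad
\|\partial_v\rho\|_{L^1}\le\frac1{\mu|a|^4}\,.
\end{equation}
\end{prop}
\begin{proof}
The formulas for $e$ and $R$ contain no derivatives of $u$ and are continuous in $u\in L^2$. By approximation we may therefore assume that $u(0)\in H^2$.

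Write $\partial_tu=f-iVu$, with $f=\frac i2\partial_x^2u+i|u|^2u$. The Zakharov-Shabat matrix
\[
\Lambda=\frac12\begin{pmatrix}-i|u|^2&-\zeta\bar u-i\bar u_x\\ \zeta u-iu_x&-i\zeta^2+i|u|^2\end{pmatrix}
\quad\text{satisfies}\quad
\partial_x\Lambda+[\Lambda,U]=\begin{pmatrix}0&\bar f\\-f&0\end{pmatrix}.
\]
So $\Lambda\Psi$ solves the linearization of \eqref{eq:zs} in the direction $f$. It is bounded and vanishes at $-\infty$, hence it is the derivative of $\Psi$ in that direction. For the direction $-iVu$ we differentiate the identity
\[
\Psi(\zeta;e^{-isV}u)=\operatorname{diag}(1,e^{-isV})\,\Psi(\zeta+sV';u)
\]
at $s=0$. The same argument applies to $\tilde\Psi$, and we obtain
\begin{equation}\label{eq:psit}
\begin{split}
\partial_t\Psi&=\Lambda\Psi-iV(0,B)^t+\delta_{V'}\Psi\,,\\
\partial_t\tilde\Psi&=-\tilde\Psi\Lambda+iV(0,\tilde B)+\delta_{V'}\tilde\Psi\,.
\end{split}
\end{equation}
Letting $x\to+\infty$ in the first line and in \eqref{eq:var} gives \eqref{eq:at}.

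We now find the contribution of each term in \eqref{eq:psit} to $\partial_t\rho$. The first term changes $n$ at the rate
\[
2\Re(\Psi^*\Lambda\Psi)=2\mu\big(v|B|^2-\Im(uA\bar B)\big)=2n(v\rho+e)\,.
\]
By \eqref{eq:rho} it contributes $-\partial_x(v\rho+e)$. The second term contributes nothing. For the third, note that a variation $\delta\Psi$ changes $\rho=\mu|B|^2/n$ by
\[
2\mu n^{-2}\Re\big(\overline{AB}\,\det(\Psi,\delta\Psi)\big)\,.
\]
We apply this to $\delta_{V'}\Psi$ and to $\delta_1\Psi=\partial_v\Psi$. By \eqref{eq:var} we get \eqref{eq:law} with
\[
R=2\mu n^{-2}\Re\Big(i\,\overline{AB}(x)\int_{-\infty}^xe^{i\zeta(x-y)}\big(V'(y)-V'(x)\big)(AB)(y)\,dy\Big)\,.
\]
Young's inequality, $n\ge|a|^2$ and $\|AB\|^2\le1/2\mu$ give the bounds on $R$ and $\partial_v\rho$. Finally $|e|\le|u|(\mu\rho)^{1/2}$, and the bound on $e$ follows from the Cauchy-Schwarz inequality and \eqref{eq:rho}.
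\end{proof}

The term $e$ is not small. For a free soliton of velocity $v_0$ it equals $(v_0-v)\rho$.

\section{Semiclassical measures}\label{s:me}

Here we show that the measures \eqref{eq:def} exist and can be read off from $\rho$. For an admissible measure $m$ on $\RR\times\Cb$ and $\varphi\in C_c(\RR)$ put
\[
K_\varphi m(\zeta)=\int\varphi(X)K(\zeta,\zeta')\,dm(X,\zeta')\,.
\]
Letting $\varphi$ approach indicator functions in Lemma \ref{l:comp}, we see that these functions, for $\mu>2M$, determine $m$. Let $\sigma_h=h^{-1}|u_h(X/h)|^2dX$. We consider the statement
\begin{equation}\label{eq:hus}
\int\varphi(hx)\rho(x,\zeta;u_h)\,dx\longrightarrow K_\varphi m(\zeta)\qquad\text{for all }\varphi\in C_c(\RR)\,.
\end{equation}

\begin{prop}\label{p:meas}
Let $\|u_h\|^2\le M$.

\noindent{\rm(i)} Along a subsequence, $\sigma_h$ has a vague limit $\sigma$ and $u_h$ has a nonlinear semiclassical measure. That measure is admissible and its $X$ marginal is at most $\sigma$.

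\noindent{\rm(ii)} If $u_h$ has the measure $m$ and $\liminf|a(\zeta;u_h)|>0$, then \eqref{eq:hus} holds at $\zeta$.

\noindent{\rm(iii)} If $m$ is admissible and \eqref{eq:hus} holds for $\mu>2M$, then $u_h$ has the measure $m$.
\end{prop}
\begin{proof}
We start with (iii). Let $I=(X_1,X_2)$, with no mass over the end points, and let $\mu>2M$. Since $\rho\ge0$, \eqref{eq:hus} gives
\[
\int_{I/h}\rho\,dx\to K\big(m(I\times\bullet)\big)(\zeta)\,,\qquad\int_{|x-X_i/h|<1}\rho\,dx\to0\,.
\]
Now $\rho\ge\mu|B|^2$ and $B$ is bounded in $H^1$, so $B(X_i/h)\to0$. Applying \eqref{eq:cut} to $u_h\one_{(-\infty,X_2/h)}$ at $x=X_1/h$ we get
\[
\log\frac1{|a(\zeta;u_h\one_{I/h})|}=\log\left|\frac{A(X_1/h)}{A(X_2/h)}\right|+o(1)=\int_{I/h}\rho\,dx+o(1)\,.
\]
Lemma \ref{l:comp} now gives \eqref{eq:def}.

To prove (i), pass to a subsequence with $\sigma_h\to\sigma$. Let $D$ be a countable dense set of points which are not atoms of $\sigma$. For $X\in D$ the mass of $u_h$ within any fixed distance of $X/h$ tends to zero. Hence
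\begin{equation}\label{eq:good}
(u_h)^*_\mu(X/h)\to0\,,\qquad X\in D\,,\ \mu>0\,.
\end{equation}
Along a further subsequence, $\mm[u_h\one_{(X_1/h,X_2/h)}]$ has a limit $\mm_{X_1,X_2}$ for all $X_1<X_2$ in $D\cup\{-\infty\}$. By \eqref{eq:cut}, \eqref{eq:good} and Lemma \ref{l:comp},
\[
\mm_{X_1,X_3}=\mm_{X_1,X_2}+\mm_{X_2,X_3}\,.
\]
For finite $X_1$ we have $|\mm_{X_1,X_2}|\le\sigma((X_1,X_2))$. Let $m$ be a vague limit of $\sum_i\delta_{X_i}\otimes\mm_{X_i,X_{i+1}}$ along finite partitions increasing to $D$. Then $m$ is admissible, its $X$ marginal is at most $\sigma$, and $m((X_1,X_2)\times\bullet)=\mm_{X_1,X_2}$ for $X_i\in D$.

Suppose that $\liminf|a(\zeta;u_h)|>0$, so that $n$ is bounded below. For $X\in D$ we have $n(X/h)=|A(X/h)|^2+o(1)$ by \eqref{eq:good}. Lemma \ref{l:comp} gives
\[
-\tfrac12\log n(X/h)\to K\mm_{-\infty,X}(\zeta)<\infty\,.
\]
Subtracting, $\int_{X_1/h}^{X_2/h}\rho\,dx\to K\mm_{X_1,X_2}(\zeta)$ for $X_i\in D$. As $\rho\ge0$ has bounded integral, \eqref{eq:hus} follows. This applies to all $\mu>2M$, so (iii) completes the proof of (i).

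A family has at most one measure. So the last paragraph, applied to an arbitrary subsequence, also proves (ii).
\end{proof}

\section{Proof of the main identity}\label{s:main}

Let $u_h$ be a sequence of solutions of \eqref{eq:gp} with $\|u_h\|^2\le M$. Put
\[
a^h_T(\zeta)=a(\zeta;u_h(T/h))\,,\qquad P^h_\varphi(T,\zeta)=\int\varphi(hx)\rho(x,\zeta;u_h(T/h))\,dx\,.
\]
For $\varphi\in C_c^\infty(\RR)$, and where $a^h_T(\zeta)\neq0$, Proposition \ref{p:law} gives
\begin{equation}\label{eq:Ph}
\big|\partial_TP^h_\varphi-vP^h_{\varphi'}-\partial_vP^h_{W'\varphi}\big|
\le\|\varphi'\|_\infty\Big(M\mu\log\frac1{|a^h_T|}\Big)^{1/2}
+\frac{h\|\varphi\|_\infty\|W''\|_\infty}{\mu^2|a^h_T|^4}\,.
\end{equation}

\begin{lem}\label{l:lim}
Along a subsequence, $a^h_T(\zeta)\to a_T(\zeta)$ locally uniformly on $\RR\times\CC_+$, and $u_h(T/h)$ has a measure $m_T$ for every $T$. The map $T\mapsto m_T$ is vaguely continuous, and
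\begin{equation}\label{eq:aT}
\int K(\zeta,\zeta')\,dm_T\le\log\frac1{|a_T(\zeta)|}\,,\qquad\int\log\frac1{|a_T(v+i\mu)|}\,dv\le\pi M\,.
\end{equation}
\end{lem}
\begin{proof}
The functions $a^h_T$ are holomorphic and bounded by $1$. By \eqref{eq:at} and \eqref{eq:bds}, $|\partial_Ta^h_T|\le\|W'\|_\infty/2\mu$. The Arzel\`a-Ascoli theorem gives the first claim.

By Proposition \ref{p:meas}(i) we may assume that $m_T$ exists for rational $T$. For $\mu>2M$, \eqref{eq:Ph} and \eqref{eq:lawb} show that $P^h_\varphi$ is Lipschitz in $T$, uniformly in $h$. So it converges for every $T$, and the limit is continuous in $T$. By compactness the limit equals $K_\varphi m_T$ for a unique admissible $m_T$, which is then continuous in $T$. By Proposition \ref{p:meas}(iii), $m_T$ is the measure of $u_h(T/h)$.

The first inequality in \eqref{eq:aT} follows from \eqref{eq:hus} and \eqref{eq:rho}. The second follows from Lemma \ref{l:trace}, \eqref{eq:K} and Fatou's lemma.
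\end{proof}

Let $\Omega=\{(T,\zeta):a_T(\zeta)\ne0\}$. This open set contains all points with $\mu>2M$, and for each $T$ it omits a discrete set of $\zeta$. We write the generator of $\Phi_T$ in the variables of integration,
\[
\Xi=v'\partial_X-W'(X)\partial_{v'}\,,
\]
and consider Liouville's equation tested against a function $F(X,\zeta')$:
\begin{equation}\label{eq:liou}
\frac d{dT}\int F\,dm_T=\int\Xi F\,dm_T\,.
\end{equation}

\begin{prop}\label{p:main}
Equation \eqref{eq:liou} holds for $F=\varphi(X)K(\zeta,\zeta')$, for all $\varphi\in C_c^\infty(\RR)$ and $(T,\zeta)\in\Omega$.
\end{prop}
\begin{proof}
Suppose that $J\times\Delta\subset\Omega$, where $J$ is an interval and $\Delta$ is a disc. By \eqref{eq:aT}, $m_T$ has no mass over $\Delta$ for $T\in J$. Both $F$ and $\Xi F$ tend to $0$ as $|v'|\to\infty$. Hence $\int F\,dm_T$ and $\int\Xi F\,dm_T$ are continuous on $\Omega$ and harmonic in $\zeta$. It is therefore enough to show that the distribution
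\[
H(T,\zeta)=\partial_T\int F\,dm_T-\int\Xi F\,dm_T
\]
vanishes on $\Omega$. We already know that $\Delta_\zeta H=0$.

Since $\partial_{v'}K=-\partial_vK$,
\[
H=\Big(\partial_TK_\varphi m_T-vK_{\varphi'}m_T-\partial_vK_{W'\varphi}m_T\Big)+\int(v-v')\varphi'(X)K\,dm_T\,.
\]
By Proposition \ref{p:meas}(ii), $P^h_\varphi\to K_\varphi m_T$ pointwise and locally boundedly on $\Omega$. The same holds with $\varphi'$ or $W'\varphi$ in place of $\varphi$. Passing to the limit in \eqref{eq:Ph}, we see that the bracket is a function bounded by $\|\varphi'\|_\infty(M\mu\log(1/|a_T|))^{1/2}$.

The last term obeys the same bound. Indeed $(v-v')^2K\le\mu$ by \eqref{eq:K}, so by \eqref{eq:aT}
\[
\Big(\int|v-v'|K\,dm_T\Big)^2\le M\mu\int K\,dm_T\le M\mu\log\frac1{|a_T|}\,.
\]
Thus $H\in L^\infty_{\rm loc}(\Omega)$, and
\begin{equation}\label{eq:H}
|H(T,\zeta)|^2\le C\mu\log\frac1{|a_T(\zeta)|}\,.
\end{equation}

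Cover $\Omega$ by countably many sets $J\times\Delta$, and test $\Delta_\zeta H=0$ against a countable dense family of functions of $\zeta$. By Weyl's lemma, for almost every $T$ the function $H(T,\bullet)$ agrees almost everywhere with a function which is harmonic off the zeros of $a_T$ and satisfies \eqref{eq:H}. Fix such a $T$ and call that function $H$.

Near a zero $\zeta_0$ of $a_T$, \eqref{eq:H} gives $H=o(\log(1/|\zeta-\zeta_0|))$. The singularity is therefore removable, and $H$ is harmonic in all of $\CC_+$. By \eqref{eq:H} and \eqref{eq:aT},
\[
\int|H(v+i\mu)|^2dv\le C\mu\,.
\]
The mean value property on the disc of radius $\mu/2$ about $\zeta$ shows that $H$ is bounded. So $H(\bullet+i\mu+i\epsilon)$ is the Poisson integral of $H(\bullet+i\epsilon)$, and the Cauchy-Schwarz inequality gives
\[
|H(v+i\mu+i\epsilon)|^2\le C\epsilon/\mu\,.
\]
Letting $\epsilon\to0$ we conclude that $H=0$.
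\end{proof}

\section{ODE analysis}\label{s:ode}

We now deduce from Proposition \ref{p:main} that $m_T$ is transported by \eqref{eq:newton}. Let $m_T^\sol$ and $m_T^\rad$ be the restrictions of $m_T$ to $\mu>0$ and to $\mu=0$.

\begin{lem}\label{l:sol}
We have $m_T^\sol=(\Phi_T)_*m_0^\sol$.
\end{lem}
\begin{proof}
Let $z_0=(X_0,\zeta_0)$ be an atom of $m^\sol_{T_0}$ of multiplicity $k$. Choose a closed disc $\Delta\subset\CC_+$ centered at $\zeta_0$ in which $\zeta_0$ is the only zero of $a_{T_0}$. For $T$ near $T_0$, Proposition \ref{p:main} applies to all $\zeta$ near $\partial\Delta$. For a polynomial $f$ and $\zeta'\in\Cb\setminus\partial\Delta$,
\[
\frac i\pi\oint_{\partial\Delta}f(\zeta)\,\partial_\zeta K(\zeta,\zeta')\,d\zeta=
\begin{cases}f(\zeta')/2\mu'\,,&\zeta'\in\Delta\,,\\0\,,&\zeta'\notin\Delta\,.\end{cases}
\]
We apply this operation to \eqref{eq:liou}, integrated in $T$. Listing the atoms $(X_j,\zeta_j)$ of $m_T^\sol$ with multiplicity, we obtain
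\begin{equation}\label{eq:mom}
\frac d{dT}\sum_{\zeta_j\in\Delta}\varphi(X_j)f(\zeta_j)
=\sum_{\zeta_j\in\Delta}\big(v_j\varphi'(X_j)f(\zeta_j)-W'(X_j)\varphi(X_j)f'(\zeta_j)\big)\,.
\end{equation}

Choose a closed interval $I$ centered at $X_0$ such that $z_0$ is the only atom of $m_{T_0}$ in $I\times\Delta$. For $T$ in a small open interval $J\ni T_0$, the measure $m_T$ has exactly $k$ atoms in $I\times\Delta$, counted with multiplicity. They stay close to $z_0$ and form an unordered $k$-tuple which is continuous in $T$.

We claim that they all equal $\Phi_{T-T_0}(z_0)$. The proof is by induction on $k$, for all $T_0$ and $z_0$ at once. Let $J'\subset J$ be the open set of times at which the $k$ points do not all coincide. It is empty if $k=1$. On $J'$ all the multiplicities are less than $k$. By the induction hypothesis, the image of the tuple under $\Phi_{-T}$ is constant on each component of $J'$. Since $T_0\notin J'$, a component would have an end point in $J\setminus J'$. By continuity and the injectivity of $\Phi_T$, the points could not all coincide at that time. Hence $J'$ is empty, and the tuple is a single point $(X(T),\zeta(T))$ repeated $k$ times.

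Now take $\varphi$ supported in $I$ in \eqref{eq:mom}. The choice $f=1$, with $\varphi=X$ near $X_0$, gives $dX/dT=v$. The choice $f=\zeta$, with $\varphi=1$ near $X_0$, gives $d\zeta/dT=-W'(X)$. This proves the claim.

Consider the set of $T$ for which $\Phi_{T-T_0}(z_0)$ is an atom of $m_T$ of multiplicity $k$. It is open by the claim. It is also closed: at a limit time the point is an atom by vague continuity, and the claim, applied at that time, shows that its multiplicity is $k$. So the set is $\RR$. As $T_0$ and $z_0$ were arbitrary, the lemma follows.
\end{proof}

\begin{lem}\label{l:rad}
We have $m_T^\rad=(\Phi_T)_*m_0^\rad$.
\end{lem}
\begin{proof}
Let $F=\varphi(X)K(\zeta,\zeta')$ with $\mu>2M$. Then $F$ and $\Xi F$ are bounded and continuous on $\mu'\le M/2$. By Lemma \ref{l:sol}, $m_T^\sol$ satisfies \eqref{eq:liou} for this $F$. By Proposition \ref{p:main}, so does $m_T^\rad$:
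\[
\int F\,dm_{T_2}^\rad-\int F\,dm_{T_1}^\rad=\int_{T_1}^{T_2}\!\!\int\Xi F\,dm_T^\rad\,dT\,.
\]
Both sides are harmonic in $\zeta\in\CC_+$, so this holds for all $\mu>0$. Integrating against $g(v)\,dv/\pi$, $g\in C_c^\infty(\RR)$, we obtain the identity for $F=\varphi(X)g_\mu(v')$, where $g_\mu$ is the Poisson integral of $g$. As $\mu\to0$, the functions $g_\mu$, $v'g_\mu$, $g_\mu'$ converge uniformly to $g$, $v'g$, $g'$. So the identity holds for $F=\varphi(X)g(v')$, and by density for all $F\in C_c^1(\RR^2)$.

The flow is $C^1$, and $F_T=F\circ\Phi_{T_1-T}$ satisfies $(\partial_T+\Xi)F_T=0$. Therefore $\int F_T\,dm_T^\rad$ is constant in $T$, which is the assertion.
\end{proof}

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}\label{s:12}

\begin{proof}[Proof of Theorem \ref{t:1}]
By Lemmas \ref{l:lim}, \ref{l:sol} and \ref{l:rad}, every sequence $h\to0$ has a subsequence along which $u_h(T/h)$ has the measure $(\Phi_T)_*m_0$. This measure does not depend on the subsequence, so \eqref{eq:def} holds for the whole family.
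\end{proof}

We say that a family $u_h$ with measure $m$ has \emph{full mass} if $\|u_h\|^2\to|m|$. In that case the inequality in Proposition \ref{p:meas}(i) is an equality. Thus $\sigma_h$ converges to the $X$ marginal of $m$, against all bounded continuous functions.

To recover the shape of the solitons we use the B\"acklund transformation, in the spirit of \cite{MP}.

\begin{lem}\label{l:one}
Suppose that $\mm[f_h]\to2\mu_0\delta_{v_0+i\mu_0}$ and $\|f_h\|^2\to2\mu_0>0$. Then there are $x_h,\gamma_h$ such that $\|f_h-\eta_{x_h,v_0,\gamma_h,\mu_0}\|\to0$.
\end{lem}
\begin{proof}
The function $a(\bullet;f_h)$ has a zero $\zeta=v+i\mu$ which tends to $v_0+i\mu_0$. At this zero put $p=|B|^2/n$ and $s=\bar AB/n$, so that $|s|^2=p(1-p)$. By \eqref{eq:norm} and \eqref{eq:bds}, $p(-\infty)=0$, $p(+\infty)=1$ and $s\in L^2$. Equation \eqref{eq:zs} gives
\[
p'=-2\Re\big((f_h+\mu s)\bar s\big)\,,\qquad s'=ivs-(1-2p)(f_h+\mu s)\,.
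\]
Let $q=f_h+2\mu s$. The first equation shows that
\[
\|q\|^2=\|f_h\|^2-2\mu\int p'\,dx=\|f_h\|^2-2\mu\to0\,.
\]
In terms of $q$ the system reads
\[
p'=2\mu p(1-p)-2\Re(q\bar s)\,,\qquad s'=ivs+(1-2p)(\mu s-q)\,.
\]
Choose $x_h$ with $p(x_h)=1/2$, and write $s(x_h)=-e^{i\gamma_h}/2$. For $q=0$ the solution with these data has $-2\mu s=\eta_{x_h,v,\gamma_h,\mu}$. By Gronwall's inequality, $e^{-i\gamma_h}f_h(x_h+\bullet)\to\eta_{0,v_0,0,\mu_0}$ in $L^2_{\rm loc}$. The norms converge as well, so the convergence holds in $L^2$.
\end{proof}

\begin{lem}\label{l:ext}
Let $u_h$ have the measure $m$ and full mass. Suppose that the restriction of $m$ to $X=X_0$ is $2\mu_0\delta_{z_0}$, where $z_0=(X_0,v_0+i\mu_0)$, $\mu_0>0$. Then there are $x_h,\gamma_h$, with $hx_h\to X_0$, such that $u_h-\eta_{x_h,v_0,\gamma_h,\mu_0}$ has the measure $m-2\mu_0\delta_{z_0}$ and full mass.
\end{lem}
\begin{proof}
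Let the intervals $I_h$ shrink to $X_0$ so slowly that $f_h=u_h\one_{I_h/h}$ satisfies the hypotheses of Lemma \ref{l:one}. The support of $f_h$ forces $hx_h\to X_0$. It remains to examine $u_h-f_h$. By \eqref{eq:def}, any subsequential measure of this family agrees with $m$ away from $X=X_0$. Its rescaled density converges to the marginal of $m-2\mu_0\delta_{z_0}$, which has no atom at $X_0$. By Proposition \ref{p:meas}(i) the measure has no mass over $X_0$. So it equals $m-2\mu_0\delta_{z_0}$. Finally $\|u_h-f_h\|^2\to|m|-2\mu_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
By Theorem \ref{t:1} and conservation of mass, $u_h(T/h)$ has full mass. This proves (a).

For (b) we apply Lemma \ref{l:ext} to the solitons one after another. After $N$ steps the remainder has full mass, and its measure is $m_T$ with $N$ atoms removed. These measures converge to $m_T^\rad$ in total variation. If there are infinitely many solitons we let $N(h)\to\infty$ slowly; it is enough to secure \eqref{eq:def} for the intervals with end points in a suitable countable dense set. We obtain $r_h$ with the measure $m_T^\rad$ and full mass. The marginal of $m_T^\rad$ has no atoms, so $\sup_y\|r_h\|_{L^2(y,y+1)}\to0$.

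To find the Wigner measure, fix $\mu>2M$ and let $w=B/A$ for the potential $r_h$. By \eqref{eq:bds}, $\|w\|_\infty\le2\|(r_h)^*_\mu\|_\infty\to0$. Also
\[
w'=i\zeta w-r_h-\bar r_hw^2\,,\qquad\rho=\mu|w|^2/(1+|w|^2)\,.
\]
Hence $w=i(D_x-\zeta)^{-1}r_h+o_{L^2}(1)$, where $D_x=-i\partial_x$, and
\[
\int\varphi(hx)\rho\,dx=\langle\varphi(hx)K(\zeta,D_x)r_h,r_h\rangle+o(1)\,,\qquad\varphi\in C_c^\infty(\RR)\,.
\]
So every subsequential Wigner measure $m'$ of $r_h$ satisfies $K_\varphi m'=K_\varphi m_T^\rad$ for $\mu>2M$. Therefore $m'=m_T^\rad$.

In (c), $u_0\one_{I/h}$ tends to $u_0$ if $0$ is interior to $I$, and to $0$ if $0\notin\bar I$. So $m_0=\delta_0\otimes\mm[u_0]$, and the mass is full. Let $X(T,v)$ be the solution of \eqref{eq:newton} starting at $(0,v)$. Two such trajectories with $v\ne v'$ have different velocities whenever they meet. So they meet at a discrete set of times. Hence the $X_j(T)$ are distinct outside a countable set of $T$. As $\nu$ has no atoms, Fubini's theorem gives
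\[
(\nu\otimes\nu)\{(v,v'):X(T,v)=X(T,v')\}=0\quad\text{for almost every }T\,.
\]
For such $T$ the marginal of $m_T^\rad$ has no atoms.
\end{proof}

\section{Proof of Theorem \ref{t:3}}\label{s:3}

The measure $\mm[u(t)]$ is vaguely continuous and has constant mass. So no atom escapes to infinity, and each $\mu_k(t)$ is continuous. Individual zeros need not be differentiable, and we work instead with $S_k=\mu_1+\dots+\mu_k\le M/2$.

\begin{lem}\label{l:gap}
If $\mu_k(t_0)-\mu_{k+1}(t_0)\ge\theta>0$, then $S_k$ is differentiable at $t_0$ and $|\dot S_k(t_0)|\le C_{M,\theta}\|V''\|_\infty$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the boundary of the union of the discs of radius $\theta/2$ about $\zeta_1(t_0),\dots,\zeta_k(t_0)$. Its length is at most $\pi\theta k\le\pi M/2$. It lies in $\theta/2\le\mu\le M$, at distance at least $\theta/2$ from the support of $\mm[u(t_0)]$. By \eqref{eq:K}, $|a|\ge\kappa\defeq e^{-4M^2/\theta^2}$ on $\Gamma$. The argument principle, \eqref{eq:at} and \eqref{eq:var} give, at $t=t_0$,
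\[
\frac d{dt}\sum_{l\le k}\zeta_l=-\frac1{2\pi i}\oint_\Gamma\frac{\partial_ta}a\,d\zeta=-\int V'Q'\,dx\,,\qquad
Q(x)\defeq\frac1{2\pi i}\oint_\Gamma\frac{\tilde\Psi\,\partial_\zeta\Psi}{a}\,d\zeta\,.
\]

Let $g=u^*_{\theta/4}$. On $\Gamma$ we have $|B|,|\tilde B|\le g$. Cauchy's estimates give $|\partial_\zeta B|\le Cg$ and $|\partial_\zeta\Psi|\le C$ there. In particular $|Q|\le C$. If $g(x)^2\le\kappa/2$, then $|A|\ge|a-B\tilde B|\ge\kappa/2$ on $\Gamma$, and
\[
\frac{\tilde\Psi\,\partial_\zeta\Psi}a=\frac{\partial_\zeta A}A+\frac{\tilde B(A\partial_\zeta B-B\partial_\zeta A)}{aA}=\frac{\partial_\zeta A}A+\OO(g^2)\,.
\]
The first term contributes an integer to $Q(x)$. Hence $|\Im Q|\le Cg^2$ for all $x$. Integrating by parts,
\[
|\dot S_k|=\Big|\int V''\Im Q\,dx\Big|\le C\|V''\|_\infty\|g\|^2\le C\|V''\|_\infty\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}(a)]
Gaps need not be present initially, so we create them with a concave barrier. For $\delta>0$ let
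\[
G(t)=\max_{k\ge0}\Big(S_k(t)-S_k(0)-\delta\sum_{l=1}^k\big(1+\tfrac1l\big)\Big)\,,\qquad S_0=0\,.
\]
Only indices $k\le M/2\delta$ can give the maximum. So $G$ is continuous, and $G(0)=0$. Suppose that the maximum at time $t_0$ is attained at $k\ge1$. Comparison with $k-1$ and $k+1$ gives
\[
\mu_k(t_0)-\mu_k(0)\ge\delta\big(1+\tfrac1k\big)\,,\qquad\mu_{k+1}(t_0)-\mu_{k+1}(0)\le\delta\big(1+\tfrac1{k+1}\big)\,.
\]
Therefore $\mu_k(t_0)-\mu_{k+1}(t_0)\ge\delta/(k(k+1))$, which is bounded below in terms of $M$ and $\delta$. Lemma \ref{l:gap} thus applies to every maximizing index $k\geq1$. So the Dini derivatives of $G$ are bounded by $C\|V''\|_\infty$, where $C=C_{M,\delta}$, and $G(t)\le C\|V''\|_\infty|t|$.

Exchanging the times $0$ and $t$, we obtain $|S_k(t)-S_k(0)|\le2\delta k+C\|V''\|_\infty|t|$ for all $k$. Hence
\[
|\mu_k(t)-\mu_k(0)|\le4\delta k+2C\|V''\|_\infty|t|\,.
\]
The left side is also at most $M/2k$, and $\min(4\delta k,M/2k)\le(2\delta M)^{1/2}$. It remains to take $\delta=\epsilon^2/2M$.
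\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}(b)]
By part (a), for $|t|\le c/h^2$ the number $\mu_j(t)$ differs by at least $\theta/2$ from all other $\mu_k(t)$, and hence from $0$. By \eqref{eq:K}, $|a|\ge c$ on the circle of radius $\theta/4$ about $\zeta_j$. The minimum principle for $a/(\zeta-\zeta_j)$ gives $|\partial_\zeta a(\zeta_j)|\ge c$.

From now on $\zeta=\zeta_j(t)$, and $x_j$ is defined by \eqref{eq:norm}. The monotonicity of $n$ and $\tilde n$, together with \eqref{eq:norm}, gives
\[
|B\tilde B|\le(n\tilde n)^{1/2}\le\min\big(n(x_j)^{1/2},e^{-\mu_j|x-x_j|}\big)\,.
\]
On the other hand $|\int B\tilde B|\ge c$ by \eqref{eq:at}. We draw three conclusions. First, $n(x_j)=\tilde n(x_j)\ge c$. Second, $u^*_{\mu_j}\ge|B|\ge c$ at some point within a bounded distance of $x_j$, which gives the lower bound on the local mass. Third,
\[
\dot\zeta_j=-\frac{\int V'B\tilde B\,dx}{\int B\tilde B\,dx}=-V'(x_j)+\OO(h^2)\,.
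\]
The real and imaginary parts of this are the last two equations in \eqref{eq:mod}.

For the first equation we may assume that $u(0)\in H^2$, since $x_j$ depends continuously on $u$ and the constants are uniform. We differentiate $\log(n/\tilde n)(y)=2\mu_j(x_j-y)$ in $t$ at fixed $y$, and then put $y=x_j$. This gives
\[
2\mu_j\dot x_j=\frac d{dt}\log(n/\tilde n)(y)\Big|_{y=x_j}\,.
\]
We evaluate the right side with \eqref{eq:psit}. The term $-\tilde\Psi\Lambda$ acts on the column $(\tilde B,-\tilde A)^t$ as the matrix $\Lambda-\operatorname{tr}\Lambda$. This column is parallel to $\Psi$, so the terms with $\Lambda$ contribute $2\Re\operatorname{tr}\Lambda=2v_j\mu_j$ in total. The terms with $V$ contribute nothing. The remaining terms, including those due to the motion of $\zeta_j$, are $\delta_b\Psi$ and $\delta_b\tilde\Psi$ with $b=V'+\dot\zeta_j=\OO(h)$. Since $n(x_j)=\tilde n(x_j)\ge c$, they contribute $\OO(h)$. Hence $\dot x_j=v_j+\OO(h)$.
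\end{proof}

We end by noting what has not been proved. Theorems \ref{t:1} and \ref{t:2} rest on compactness and give no rate, so for a single soliton they do not recover the $h^2$ accuracy of \cite{HZ}. We do not know whether the time $h^{-2}$ in Theorem \ref{t:3} is optimal, and on that time scale we do not follow the radiation in phase space. The method needs the integrability of the equation with $V=0$. It also needs bounded mass, and says nothing about gases of positive density, whose mass is of order $1/h$.

\end{document}
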